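# The Chern–Weil formula for singular Kähler–Einstein metrics, and the energy identity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $L^2$ norm of the curvature of a singular Kähler–Einstein metric on a compact klt Kähler space is given by orbifold Chern numbers, exactly as in the smooth case. We deduce the energy identity for noncollapsed degenerations of polarized Kähler–Einstein manifolds in higher dimensions.

## 1. Introduction

We write $dd^c=i\partial\bar\partial$, $\Delta=2\operatorname{tr}_\omega dd^c$ and $dV=\omega^n/n!$. The second Chern form of a Kähler metric satisfies
$$c_2(\omega)\wedge\frac{\omega^{n-2}}{(n-2)!}=\frac1{32\pi^2}\big(|\mathrm{Rm}|^2-4|\mathrm{Ric}|^2+\mathrm{scal}^2\big)\,dV. \tag{1}$$
So the curvature energy of a compact Kähler–Einstein manifold is topological. The problem treated here is whether this remains true on singular varieties, where no model for the metric is available near a general singular point.

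Let $(X,\omega_X)$ be a compact connected normal Kähler space of dimension $n\ge2$ with klt singularities, and put $M=X_{\rm reg}$. Let $\mu_X$ be the measure defined by a smooth metric on $K_X$. We consider positive currents
$$\omega=\omega_X+dd^c\varphi,\qquad \varphi\in L^\infty,\qquad \omega^n=e^{-\lambda\varphi}\mu_X,\qquad\lambda\in\mathbb R. \tag{2}$$
They are Kähler metrics on $M$ with $\mathrm{Ric}\,\omega=\lambda\omega+\alpha$, where $\alpha$ is smooth on $X$. They include all singular Kähler–Einstein metrics, and every Kähler class contains some [EGZ, BBEGZ].

Outside an analytic set $Z$ of codimension at least 3, $X$ is locally $\mathbb C^{n-2}\times\mathbb C^2/\Gamma$. This allows one to define the orbifold Chern class $\hat c_2(X)$ [GK].

**Theorem A.** *Let $\omega$ satisfy (2). Then $\mathrm{Rm}\in L^2(M)$, the forms $c_2(\omega)\wedge\omega^p$ extend by zero to closed currents on $X$, and*
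$$\int_M c_2(\omega)\wedge\omega^{n-2}=\hat c_2(X)\cdot[\omega]^{n-2}.$$
*In particular, if $\mathrm{Ric}\,\omega=\lambda\omega$, then*
$$\int_M|\mathrm{Rm}^\circ|^2dV=\frac{32\pi^2}{(n-2)!}\Big(\hat c_2(X)-\frac n{2(n+1)}c_1(X)^2\Big)\cdot[\omega]^{n-2},$$
*where $\mathrm{Rm}^\circ$ is $\mathrm{Rm}$ minus its component of constant holomorphic sectional curvature.*

Now let $(X_i,\omega_i)$ be compact Kähler manifolds of dimension $n\ge3$ with bounded diameters and $\mathrm{Ric}\,\omega_i=\lambda\omega_i$. Assume either that $\lambda=\pm1$, or that $\lambda=0$, $K_{X_i}$ is trivial and $[\omega_i]/2\pi$ is integral. By [DS], a subsequence converges to a klt Kähler–Einstein variety $(X,\omega)$. Let $S$ run over the codimension two components of $X_{\rm sing}$, with orbifold groups $\Gamma_S$.

A *bubble* is a nonflat Ricci-flat ALE 4-orbifold $N$ such that $(X_i,s_i^{-2}\omega_i,y_i)\to\mathbb C^{n-2}\times N$ for some centres $y_i$ and scales $s_i\to0$. Two bubbles are identified if $s_i/s_i'+s_i'/s_i+d(y_i,y_i')/s_i$ stays bounded.

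**Theorem B (energy identity).** *Along a subsequence there are constants $e_S>0$ such that, as measures,*
$$|\mathrm{Rm}_i|^2dV_i\longrightarrow|\mathrm{Rm}|^2dV+32\pi^2\sum_Se_S\,\mathcal H^{2n-4}|_{S\setminus Z}.$$
*For every $x\in S\setminus Z$ there are, along a further subsequence, transverse holomorphic slices $\Sigma_i\subset X_i$ shrinking to $x$ on which only finitely many bubbles $N_j$ are centred, and*
$$e_S=\chi(\Sigma_i)-\frac1{|\Gamma_S|}=\frac1{32\pi^2}\sum_j\int_{N_j}|\mathrm{Rm}|^2 .$$

In particular, no energy is lost if and only if $X$ is smooth in codimension two.

### Previous results

Theorem A is classical for orbifolds. It can also be checked directly when the metric has known conical asymptotics, as in [HS]. Orbifold regularity of Kähler–Einstein metrics away from $Z$ is due to [LT, GPP].

Finiteness of the energy is known for limits of smooth Einstein metrics [JN]. Stable sheaves carry Hermite–Einstein metrics with $L^2$ curvature [C+], also over singular Kähler–Einstein metrics [Jin]. So the finiteness in Theorem A is close to known results. However, those arguments approximate and apply Fatou's lemma, and they yield only inequalities.

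Guenancia and Păun [GP] obtained a Chern–Weil *equality* for Hermite–Einstein sheaves. Their base metric must be the restriction of a smooth form near $Z$, which excludes Kähler–Einstein metrics. To my knowledge, the equality in Theorem A was open for $n\ge3$, even for smoothable varieties and for isolated singularities.

The energy identity for Einstein metrics is classical in real dimension four [Ba, AC]. In higher dimensions the known results include the structure theory of [CCT, CT, CN] and the $L^2$ bound of [JN]. Theorem B is the polarized Kähler–Einstein counterpart of the Yang–Mills energy identity of [NV].

### Method

The key idea is taken from [GP]. An integrable Chern 4-form is automatically closed across a set of complex codimension 3, and $\omega_X^{n-2}$ can be moved off that set by an exact form.

This handles smooth test forms only. To reach $\omega^{n-2}$, we approximate $\omega$ locally by smooth forms that are *uniformly bounded by $\omega$* (Theorem 4.1). Besides published results, the proof uses the three facts below, which rely on the preprints [CCHSTT], [GSS] and [GP].

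## 2. Preliminaries

Fix a resolution $\pi:Y\to X$ that is an isomorphism over $M$ and has a divisor as exceptional set. Fix $\psi\le-1$, smooth on $M$ and with logarithmic poles along all exceptional components, such that $\omega_Y=\pi^*\omega_X+dd^c\psi$ extends from $M$ to a Kähler form on $Y$.

**(F1)** [CCHSTT, Theorem 1.2, Proposition 3.1]. We have $\omega\ge c\,\omega_X$. There are Kähler forms $\omega_\varepsilon=\pi^*\omega_X+\varepsilon\omega_Y+dd^c\varphi_\varepsilon$ on $Y$ converging to $\omega$ in $C^\infty_{\rm loc}(M)$ along a sequence $\varepsilon\to0$. The $\varphi_\varepsilon$ are uniformly bounded, and $\omega_\varepsilon^n/\omega_Y^n$ is bounded in some $L^p$ with $p>1$.

Consequently $\mathrm{Ric}\,\omega$ and all smooth forms on $X$ are $\omega$-bounded. Also, $\psi$ is uniformly bounded in $L^q(\omega_\varepsilon)$ for each $q<\infty$.

**(F2)** [GSS, Theorem 1.1, Corollary 1.1]. The completion of $(M,\omega,dV)$ is a noncollapsed $\mathrm{RCD}(-K,2n)$ space for some $K$. The identity of $M$ extends to a homeomorphism of this space with $X$.

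**(F3)** [GP, Proposition 5.4 and the discussion after it]. One can write $\omega_X^{n-2}=\Omega+d\gamma$, with $\Omega,\gamma$ smooth and $\Omega$ supported off $Z$. For any orbifold metric $h$ on the tangent bundle of $X\setminus Z$, one has $\hat c_2(X)\cdot[\omega_X]^{n-2}=\int c_2(h)\wedge\Omega$.

Choose a smooth $\xi:\mathbb R\to[0,1]$ with $\xi=0$ on $(-\infty,-2]$ and $\xi=1$ on $[-1,\infty)$. Put $\chi_R=\xi(\psi/R)\in C_c^\infty(M)$.

**Lemma 2.1.** *As $R\to\infty$, $\ \int_M|\psi|\,(|\nabla\chi_R|^2+|\Delta\chi_R|)\,dV\to0$.*

*Proof.* The form $\Delta\psi\,dV$ is a multiple of $(\omega_Y-\pi^*\omega_X)\wedge\omega^{n-1}$, so it is integrable. Its integral over $M$ is zero, because $\varphi$ is bounded and exceptional divisors have degree zero against $\pi^*[\omega_X]^{n-1}$.

Take $\zeta$ nondecreasing, equal to $0$ on $(-\infty,-3]$ and to $1$ on $[-\frac12,\infty)$, with $\zeta'>0$ on $[-2,-1]$. Then
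$$R^{-1}\int\zeta'(\psi/R)|\nabla\psi|^2=-\int\zeta(\psi/R)\Delta\psi\longrightarrow0 .$$
Hence the integral of $|\Delta\psi|+R^{-1}|\nabla\psi|^2$ over $\{R\le|\psi|\le2R\}$ tends to zero. This implies the lemma. ∎

In particular, the divergence theorem holds across $X_{\rm sing}$ for $L^2$ vector fields on $M$ with $L^1$ divergence. We use this without comment. Below, $G_t(u)=\int_0^u\min(v,t)\,dv$, so $G_t(u)\le\min(tu,u^2)$.

**Lemma 2.2.** *Let $U\subset X$ be open. Let $f\in C^2(U\cap M)$ satisfy $0\le f\le C|\psi|$ and $\Delta f\ge-C$. Then, locally on $U$, $f$ is bounded, $f\in W^{1,2}$ and $\Delta f\in L^1$.*

*Proof.* We have $\Delta G_t(f)\ge 1_{\{f<t\}}|\nabla f|^2-Cf$. Test this with $\chi_R\eta$, where $\eta\ge0$ is smooth with compact support in $U$, and let $R\to\infty$. Lemma 2.1 gives
$$\int_{\{f<t\}}\eta|\nabla f|^2\le C_\eta\int_{\operatorname{supp}\eta}(f+f^2).$$
So $\nabla f\in L^2_{\rm loc}(U)$. Approximating by $\chi_R\min(f,t)$ shows that $f\in W^{1,2}_{\rm loc}(U)$. Testing $\Delta f+C\ge0$ with $\chi_R\eta$ gives $\Delta f\in L^1_{\rm loc}(U)$. Thus $\Delta f\ge -C$ weakly on $U$, and Moser iteration on the RCD space gives local boundedness. ∎

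## 3. The Chern form is a closed current

**Proposition 3.1.** $\int_M|\mathrm{Rm}|^2dV<\infty$.

*Proof.* We approximate the metric on $T_M$ by smooth metrics on $T_Y$ whose mean curvatures are bounded in $L^2$.

For Hermitian metrics $h,h'$, write $P=e^s=h^{-1}h'$ and $\delta(h,h')=|s|$. Pointwise, $\delta$ is the distance in the nonpositively curved space $GL_n(\mathbb C)/U(n)$. Put $K_h=2i\Lambda_{\omega_\varepsilon}F_h$. We use the standard inequalities (cf. [UY])
$$\Delta_\varepsilon|s|\ge\operatorname{tr}\big(s(K_h-K_{h'})\big)/|s|, \tag{3}$$
$$\Delta_\varepsilon\operatorname{tr}P\ge c|\nabla P|^2-C(|K_h|+|K_{h'}|)\quad\text{where }|s|\le1. \tag{4}$$
Inequality (3) holds weakly, with right side $0$ where $s=0$.

Now let $h$ be the metric defined by $\omega$ on $T_M$, and $h_Y$ the one defined by $\omega_Y$. By (2) and (F1), $\delta(h,h_Y)\le C|\psi|$.

Fix $m\ge1$. Interpolate geodesically between $h_Y$ and $h$, with parameter $\chi_R$ for large $R$. This gives a smooth metric $h_0$ on $T_Y$ with $h_0=h$ on $\{\psi\ge-m\}$ and $\|\delta(h,h_0)\|_{L^2(\omega)}\le1/m$. The perturbed equation
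$$K_{h_\varepsilon}+m\log(h_0^{-1}h_\varepsilon)=0$$
has a smooth solution on $Y$, by the continuity method of [UY]. This requires no stability, since the maximum principle bounds $\delta(h_0,h_\varepsilon)$ by $\sup|K_{h_0}|/m$.

*Step 1: a logarithmic bound.* By (3), $v=\delta(h_0,h_\varepsilon)$ satisfies $\Delta_\varepsilon v\ge mv-A\operatorname{tr}_{\omega_\varepsilon}\omega_Y$, with $A$ independent of $\varepsilon$. Also
$$\Delta_\varepsilon(\psi-\varphi_\varepsilon)\ge2\operatorname{tr}_{\omega_\varepsilon}\omega_Y-2n.$$
So $v\le2nA/m$ at a maximum of $v+A(\psi-\varphi_\varepsilon)$. It follows that $u_\varepsilon:=\delta(h,h_\varepsilon)\le C_m|\psi|$, uniformly in $\varepsilon$.

*Step 2: an $L^2$ bound.* The inverse of the exponential map at $h_\varepsilon$ is 1-Lipschitz. Hence
$$|\log(h^{-1}h_\varepsilon)-\log(h_0^{-1}h_\varepsilon)|_{h_\varepsilon}\le\delta(h,h_0).$$
So (3) gives $\Delta_\varepsilon u_\varepsilon\ge m(u_\varepsilon-f_\varepsilon)$ on $M$, where $f_\varepsilon=\delta(h,h_0)+|K_h|/m$. Apply the convex function $G_t$ and test with $\chi_R$:
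$$\int\chi_R\min(u_\varepsilon,t)\,u_\varepsilon\,dV_\varepsilon\le\|u_\varepsilon\|\,\|\chi_Rf_\varepsilon\|+tC_m\int|\psi||\Delta_\varepsilon\chi_R|\,dV_\varepsilon .$$
The norms are those of $L^2(\omega_\varepsilon)$. By Step 1, the left side differs from $\|u_\varepsilon\|^2$ by an amount that is uniformly small when $R$ and $t$ are large.

Let $\varepsilon\to0$, then $R\to\infty$, then $t\to\infty$. Since $\mathrm{Ric}\,\omega$ is bounded, we get $\limsup_\varepsilon\|u_\varepsilon\|\le C/m$, with $C$ independent of $m$.

*Step 3: conclusion.* Choose $\varepsilon=\varepsilon(m)\to0$ fast enough. Then
$$\|K_{h_\varepsilon}\|\le m\big(\|u_\varepsilon\|+\|\delta(h,h_0)\|\big)\le C.$$
By Chern–Weil theory on $Y$, $\|F_{h_\varepsilon}\|^2-\|\Lambda_{\omega_\varepsilon} F_{h_\varepsilon}\|^2$ is a fixed multiple of $\mathrm{ch}_2(Y)\cdot[\omega_\varepsilon]^{n-2}$. So $\|F_{h_\varepsilon}\|\le C$.

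On a fixed compact subset of $M$ we have $h_0=h$ for large $m$, so $\Delta_\varepsilon u_\varepsilon\ge-C$ there. As $\|u_\varepsilon\|\to0$, the mean value inequality gives $u_\varepsilon\to0$ locally uniformly. By (4), $h_\varepsilon\to h$ weakly in $W^{1,2}_{\rm loc}$. Thus $F_{h_\varepsilon}\to F_h$ as distributions, and lower semicontinuity gives $\|F_h\|_{L^2(\omega)}\le C$. ∎

**Lemma 3.2** (cf. [LT, GPP]). *The metric $\omega$ is orbifold smooth on $X\setminus Z$.*

*Proof.* Take a chart $V\to V/\Gamma$, with $V\subset\mathbb C^n$ and $\Gamma\subset U(n)$ acting freely in codimension one. The function $f=\log(1+\sum|dz_j|_\omega^2)$ is $\Gamma$-invariant. Bochner's formula gives $\Delta f\ge-C$. By (F1) and the Łojasiewicz inequality, $f\le C|\psi|$. So $f$ is locally bounded, by Lemma 2.2.

Since $\mu_X$ lifts to a smooth positive volume form, (2) now shows that $\omega$ is locally uniformly equivalent to the Euclidean metric on $V$. Its potential is therefore $C^{1,\beta}$. It is then $C^{2,\beta}$ by [Wa], and smooth by Schauder theory. ∎

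The next statement is the Guenancia–Păun argument [GP, Theorem 4.1], phrased with flat currents.

**Proposition 3.3.** *The form $\Theta=c_2(\omega)$ defines a closed current of order zero on $X$.*

*Proof.* It has finite mass by Proposition 3.1 and (F1). It is closed on $X\setminus Z$, by Lemma 3.2 and Stokes' theorem in orbifold charts.

In a local embedding, $\Theta$ is the limit in mass of the locally normal currents $\chi_R\Theta$. So $\Theta$ and $d\Theta$ are locally flat. The current $d\Theta$ has dimension $2n-5$ and is supported in $Z$, where $\mathcal H^{2n-5}(Z)=0$ for the Euclidean metric. Hence it vanishes by [Fe, 4.1.20]. ∎

## 4. Approximation by uniformly bounded smooth forms

Let $U$ be the intersection of $X$ with a small ball in a local embedding. Write $\omega=dd^c\phi$ on $U$ with $\phi$ bounded, and let $Q\subset U$ be compact.

**Theorem 4.1.** *There are smooth functions $\phi_j$, defined near $Q$, such that $\phi_j\to\phi$ uniformly on $Q$ and $0\le dd^c\phi_j\le C\omega$ on $Q\cap M$, with $C$ independent of $j$.*

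For polarized metrics this also follows from the partial $C^0$ estimate of [GSS]. Our proof works in any Kähler class. It combines the peak sections of [DS] with a scale-by-scale improvement in the spirit of [LS].

### 4.1. Conical scales

Let $\vartheta(x,r)$ be the Bishop–Gromov volume ratio. It is nonincreasing in $r$, at most $1$, and bounded below by a positive constant for $r\le1$. Call $(x,r)$ *$\epsilon$-conical* if
$$r\le\epsilon^2\quad\text{and}\quad\vartheta(x,\epsilon r)-\vartheta(x,r/\epsilon)\le\epsilon.$$
By monotonicity, for each $x$ at most $L(\epsilon)$ of the scales $2^{-j}$, $j\ge 0$, fail to be $\epsilon$-conical.

A *conical sequence* consists of $\epsilon_i$-conical pairs $(x_i,r_i)$ with $\epsilon_i\to0$. Along such a sequence we use the metrics $r_i^{-2}\omega$, write $B_R$ for the ball about $x_i$, and pass to subsequences freely. Then $|\mathrm{Ric}|\to0$, and the spaces converge to a metric cone $(\mathcal C,o)$ [DG]. On $\mathcal C$, the function $b=d(o,\cdot)^2/2$ satisfies $\Delta b=2n$ and $|\nabla b|^2=2b$.

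We use the mean value inequality and the following standard facts on RCD spaces.

* Solutions of $\Delta u=\text{const}$ satisfy interior gradient estimates [Ji]. In particular, $\phi$ is locally Lipschitz.
* There are cutoff functions with controlled gradient and Laplacian [MN].
* Uniformly bounded solutions of $\Delta u_i=c$ on $B_R$ subconverge to a solution on the limit. On smaller balls the convergence is uniform and strong in $W^{1,2}$, so inner products of gradients converge strongly in $L^1$. Every harmonic function on $B_R\subset\mathcal C$ is such a limit on any smaller ball [AH].

**Lemma 4.2.** *For each $R$ there are uniformly Lipschitz functions $b_i\to b$ on $B_R$ with $\Delta b_i=2n$ and*
$$\big\||\nabla b_i|^2-2b_i\big\|_{L^1}\to0,\qquad \|H_i\|_{L^2}\to0,\quad\text{where }H_i=\nabla^2b_i-g .$$

*Proof.* Solve $\Delta\tilde b_i=2n$ on $B_{4R}$ with zero boundary values, and take a limit $\tilde b$. Define $b_i$ by adding to $\tilde b_i$ harmonic functions converging to $b-\tilde b$ on $B_{3R}$. This gives the first limit on $B_{2R}$. The second follows by testing
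$$\tfrac12\Delta(|\nabla b_i|^2-2b_i)=|H_i|^2+\mathrm{Ric}(\nabla b_i,\nabla b_i)$$
against a cutoff with bounded Laplacian, which Lemma 2.2 permits. ∎

### 4.2. A Poincaré lemma

**Lemma 4.3.** *Along a conical sequence, let $a_i$ be smooth 1-forms on $B_1\cap M$ with*
$$|a_i|\le C,\qquad d^*a_i=0,\qquad d^*da_i=0,\qquad\|da_i\|_{L^2}\to0 .$$
*Then, along a subsequence, there are harmonic functions $v_i$ on $B_{1/2}$ with $\sup_{B_{1/2}\cap M}|a_i-dv_i|\to0$.*

*Proof.* We first put $a_i$ in an approximate radial gauge. Bochner's formula gives $\frac12\Delta|a_i|^2=|\nabla a_i|^2+\mathrm{Ric}(a_i,a_i)$, so $\nabla a_i$ is bounded in $L^2_{\rm loc}(B_1)$. Put $w_i=a_i(\nabla b_i)$. Since $d^*a_i=0$,
$$\Delta w_i=2\langle\nabla a_i,H_i\rangle+2\,\mathrm{Ric}(a_i,db_i)\longrightarrow0\quad\text{in }L^1_{\rm loc}(B_1).$$
Let $\tilde w_i$ be the harmonic replacement of $w_i$ on $B_{0.9}$. Both functions are uniformly bounded, so
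$$\int_{B_{0.9}}|\nabla(w_i-\tilde w_i)|^2\le C\int_{B_{0.9}}|\Delta w_i|\to0.$$
Thus $w_i$ converges in $L^2_{\rm loc}$ to a harmonic function $w$ on $B_{0.9}\subset\mathcal C$.

Using the dilations of the cone, define
$$v(y)=\int_0^1\big(w(ty)-w(o)\big)\frac{dt}t .$$
The integral converges locally uniformly because $w$ is locally Lipschitz. So $v$ is harmonic, and $\langle\nabla v,\nabla b\rangle=w-w(o)$.

Choose harmonic $v_i\to v$ on $B_{0.8}$. On $B_{3/4}$, the forms $a=a_i-dv_i$ satisfy the hypotheses of the lemma, and $f=a(\nabla b_i)-w(o)$ tends to $0$ in $L^1$. Identifying forms with vectors, a direct computation gives
$$\operatorname{div}\big(\tfrac12|a|^2\nabla b_i-fa\big)=(n-1)|a|^2-H_i(a,a)+da(\nabla b_i,a).$$

Test this against $\zeta(b_i)$, where $\zeta$ is smooth and supported in $(-\infty,\frac14)$. Let $\sigma$ be a weak limit of the measures $(b_i)_*(|a|^2dV)$. By Lemma 4.2,
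$$\int\big(t\zeta'(t)+(n-1)\zeta(t)\big)\,d\sigma(t)=0 .$$
Hence $\sigma=c\,t^{n-2}dt$ on $(0,\frac14)$. But $a$ is bounded, so $\sigma([0,t))\le Ct^n$. This forces $\sigma=0$ on $[0,\frac14)$.

Therefore $\|a\|_{L^2(B_{0.7})}\to0$. The mean value inequality for $|a|^2$ finishes the proof. ∎

On a Kähler manifold, $d^*d^cu=0$ and $d^*dd^cu=-d^c\Delta u$. So $d^cu-dv$ satisfies the two equations of Lemma 4.3 whenever $\Delta u$ is constant and $v$ is harmonic.

**Lemma 4.4.** *The quantity*
$$E(x,r)=\inf\Big\{r^{-1}\sup_{B(x,r)\cap M}|d^c\phi-dv|\ :\ v\text{ harmonic on }B(x,r)\Big\}$$
*is uniformly bounded for $x\in Q$ and small $r$.*

*Proof.* It is bounded at a fixed small dyadic scale, since $\phi$ is locally Lipschitz. Also $E(x,r')\le2E(x,r)$ for $r/2\le r'\le r$.

We claim that for some $\epsilon>0$, if $(x,r)$ is $\epsilon$-conical and $E(x,r)\ge1/\epsilon$, then $E(x,r/2)\le E(x,r)$.

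Otherwise there is a conical sequence with $E(x_i,r_i/2)>E(x_i,r_i)=:E_i\to\infty$. In the rescaled metric, choose harmonic $v_i$ such that
$$a_i=\big(d^c(r_i^{-2}\phi)-dv_i\big)/E_i$$
has norm at most $2$ on $B_1$. Then $|da_i|\le C/E_i\to0$. Lemma 4.3 gives $E(x_i,r_i/2)=o(E_i)$, a contradiction.

So $\max(E(x,2^{-j}),2/\epsilon)$ increases for at most $L(\epsilon)$ values of $j$, each time by a factor at most $2$. ∎

### 4.3. Bergman kernels

For $f$ holomorphic on $U$, put $|f|_k^2=|f|^2e^{-k\phi}$ and $\|f\|_k^2=\int_U|f|_k^2\,k^ndV$. Let $\nabla f=\partial f-kf\partial\phi$, measured with the weight $e^{-k\phi}$ and the metric $k\omega$.

The function $q=|f|_k^2+|\nabla f|_k^2$ is locally bounded, since $f$ and $\phi$ are locally Lipschitz. Bochner's formula gives $\Delta_{k\omega}q\ge-Cq$ and $\Delta_{k\omega}|f|_k^2\ge c|\nabla f|_k^2-C|f|_k^2$. So for large $k$, on a fixed neighbourhood of $Q$,
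$$|f|_k+|\nabla f|_k\le C\|f\|_k. \tag{5}$$
Let $\rho_k(x)=\sup_f|f|_k^2(x)/\|f\|_k^2$ be the Bergman kernel.

**Lemma 4.5.** *There are $\epsilon,c>0$ such that $\rho_k(x)\ge c$ whenever $x\in Q$ and $(x,k^{-1/2})$ is $\epsilon$-conical.*

*Proof.* Otherwise $\rho_{k_i}(x_i)\to0$ along a conical sequence with $r_i=k_i^{-1/2}$. Fix a large $R$, and take $b_i$ on $B_{2R}$ from Lemma 4.2.

By Lemma 4.4 there are harmonic $v_i$ such that $a_i=d^c(k_i\phi-b_i)-dv_i$ is bounded on $B_{2R}$. Moreover $|da_i|\le C|H_i|$. By Lemma 4.3 at scale $2Rr_i$, we can change $v_i$ so that $\sup_{B_R}|a_i|\to0$.

Put $\Phi_i=\frac12(k_i\phi-b_i)+\sqrt{-1}\,v_i$. Then $a_i^{0,1}=\sqrt{-1}\,\bar\partial\Phi_i$. Let $\eta$ be a 1-Lipschitz cutoff equal to $1$ on $B_{R-2}$ and to $0$ outside $B_{R-1}$. Then $s_i=\eta e^{\Phi_i}$ satisfies $|s_i|_{k_i}^2=\eta^2e^{-b_i}$, and
$$\limsup_i\|s_i\|^2\le(2\pi)^n,\qquad\limsup_i\|\bar\partial s_i\|^2\le CR^{2n}e^{-(R-2)^2/2}.$$

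The manifold $U\cap M$ carries a complete Kähler metric, and $k_i\omega+\mathrm{Ric}\,\omega\ge k_i\omega/2$. By the $L^2$ estimate of [De1], there is a holomorphic $f_i$ on $U\cap M$ with $\|f_i-s_i\|\le C\|\bar\partial s_i\|$. It extends to $U$ by normality.

For large $i$, the norms $\|f_i\|$ are bounded independently of $R$. Thus $|f_i|_{k_i}(x_i)\to0$. By (5), $|f_i|_{k_i}\le\frac12$ on a ball $B_\delta$, where $\delta\le\frac12$ is independent of $R$. But $|s_i|_{k_i}\ge\frac34$ on this ball. Hence $\|f_i-s_i\|^2\ge c\,\delta^{2n}$, which is false for large $R$. ∎

*Proof of Theorem 4.1.* Let $L=L(\epsilon)$, with $\epsilon$ from Lemma 4.5. For large $j$ put $k_l=4^{j+l}$ for $0\le l\le L$, and $k=k_L$. At each $x\in Q$, one of these $L+1$ scales is $\epsilon$-conical, so $\max_l\rho_{k_l}(x)\ge c$.

By compactness of $Q$, there are finite $\|\cdot\|_{k_l}$-orthonormal families $\mathbf f_l$ with $\max_l|\mathbf f_l|_{k_l}^2>c/2$ on $Q$. By (5) and Bessel's inequality, $|\mathbf f_l|_{k_l}+|\nabla\mathbf f_l|_{k_l}\le C$. So the holomorphic vector
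$$\mathbf f=\bigoplus_{l=0}^L\mathbf f_l^{\otimes4^{L-l}}$$
satisfies $C^{-1}\le|\mathbf f|_k\le C$ and $|\nabla\mathbf f|_k\le C$ on $Q$.

Put $\phi_j=k^{-1}\log|\mathbf f|^2$. Then $|\phi_j-\phi|\le C/k$, and
$$0\le dd^c\phi_j\le C\,\frac{|\nabla\mathbf f|_k^2}{|\mathbf f|_k^2}\,\omega\le C\omega .\qquad∎$$

## 5. Proof of Theorem A

Put $T_p=c_2(\omega)\wedge\omega^p$. By Proposition 3.1, $|T_p|_\omega\in L^1(dV)$. By Proposition 3.3, $T_0$ is closed on $X$.

Suppose that $T_p$ is closed, with $p\le n-3$. Having pure type, it is also $d^c$-closed. For a smooth test form $\eta$ supported in the interior of $Q$, we therefore have
$$\int\phi_j\,T_p\wedge dd^c\eta=\int dd^c\phi_j\wedge T_p\wedge\eta .$$
The forms $dd^c\phi_j$ are uniformly $\omega$-bounded and converge to $\omega$ as distributions on $M$. So they converge against every $L^1$ form. In the limit we get $dd^c(\phi T_p)=T_{p+1}$ across the singular set. Hence $T_{p+1}$ is closed, and globally
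$$T_{p+1}=\omega_X\wedge T_p+dd^c(\varphi T_p)\quad\text{on }X. \tag{6}$$

Pair (6) with $\omega_X^{n-3-p}$ for each $p$. Then use (F3), Proposition 3.3 and Lemma 3.2:
$$\int_MT_{n-2}=\int_MT_0\wedge\omega_X^{n-2}=\int_MT_0\wedge\Omega=\hat c_2(X)\cdot[\omega]^{n-2}.$$

In the Einstein case, $c_1(X)=\lambda[\omega]/2\pi$ and $|\mathrm{Rm}|^2=|\mathrm{Rm}^\circ|^2+8n\lambda^2/(n+1)$. The last formula of the theorem now follows from (1). ∎

## 6. Proof of Theorem B

We pass to subsequences freely. Put $\mu_i=|\mathrm{Rm}_i|^2dV_i/32\pi^2$. By [JN], $\mu_i(B(y,r))\le Cr^{2n-4}$.

### Step 1: the limit measure

By [DS], the $X_i$ admit uniformly Lipschitz embeddings in a fixed projective space, converging to an embedding of $X$. Moreover $\omega_i=\theta+dd^c\varphi_i$ and $\omega=\theta+dd^c\varphi$, where $\theta$ is a multiple of the Fubini–Study form, $\varphi$ is continuous, and $\varphi_i\to\varphi$ uniformly. The convergence is smooth over $M$.

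The closed currents $T_{i,p}=c_2(\omega_i)\wedge\omega_i^p$ thus have bounded mass. By Proposition 3.3, $\lim T_{i,0}-T_0$ is a closed current of order zero and bidimension $(n-2,n-2)$, supported on $X_{\rm sing}$. By the support theorems [De2, III.2], it equals $\sum e_S[S]$ for some real constants $e_S$.

Now $T_{i,p+1}=\theta\wedge T_{i,p}+dd^c(\varphi_iT_{i,p})$. Comparing with (6) gives, by induction on $p$,
$$T_{i,p}\longrightarrow T_p+\sum_Se_S\,[S]\wedge\omega^p .$$
The last products are Bedford–Taylor products, which do not charge $S\cap Z$. Take $p=n-2$, and use (1) and the convergence of volume measures. This proves the first formula of the theorem.

### Step 2: the Euler characteristic

Fix $x\in S\setminus Z$, and write $e=e_S$ and $\Gamma=\Gamma_S$. Choose ambient affine functions $z=(z_1,\dots,z_{n-2})$ vanishing at $x$, with $dz$ isometric on $T_xS$.

Rescale distances by $\tau_i^{-1}$, where $\tau_i\to0$ slowly, and put $u_i=z/\tau_i$. From now on all quantities refer to the rescaled metrics. By Lemma 3.2, Step 1 and a diagonal argument:

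* $X_i\to\mathbb C^{n-2}\times\mathbb C^2/\Gamma$, smoothly off the axis $\mathbb C^{n-2}\times\{0\}$;
* $u_i$ converges to the projection onto $\mathbb C^{n-2}$;
* both $\mu_i$ and $c_2(\omega_i)\wedge u_i^*\mathrm{vol}$ converge to $e\,\mathcal H^{2n-4}$ on the axis.

For $|t|<1$, let $\Sigma_{i,t}$ be the part of $u_i^{-1}(t)$ enclosed by a hypersurface converging smoothly to $\mathbb C^{n-2}\times S^3/\Gamma$. Critical points of $u_i$ stay away from this hypersurface. So the critical values form a proper analytic subset of the ball. Its complement is connected, and hence $\chi_i=\chi(\Sigma_{i,t})$ is the same for all regular values $t$.

For such $t$, we have $TX_i|_{\Sigma_{i,t}}\cong T\Sigma_{i,t}\oplus\mathbb C^{n-2}$. Near the boundary, the ambient connection and the direct sum connection differ by $o(1)$ in $C^1$. The Chern–Gauss–Bonnet formula with boundary gives, uniformly in $t$,
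$$\int_{\Sigma_{i,t}}c_2(\omega_i)=\chi_i-\frac1{|\Gamma|}+o(1).$$
Integrating over $t$ shows that $e=\chi_i-1/|\Gamma|$ for large $i$.

### Step 3: a good slice

We recall two facts about blow-up limits $(X_i,r_i^{-1}d,y_i)\to(\mathbb C^{n-2}\times N,y)$.

(a) $N$ is a Ricci-flat ALE orbifold with finitely many singular points, and the convergence is smooth on the regular part. Indeed, the tangent cones of $N$ have the form $\mathbb R^4/G$ by [CN]. Its energy is finite by [JN], so [BKN] applies.

(b) There is $\epsilon_0>0$ such that $y$ is regular if $\mu_i(B(y_i,r_i))\le\epsilon_0r_i^{2n-4}$. Indeed, by [CCT], a ball close to a vertex ball of $\mathbb C^{n-2}\times\mathbb R^4/G$, with $G\ne1$, carries a definite scale-invariant energy. If $y$ is singular, apply this to a maximal disjoint family of small balls centred on the axis through $y$.

For a real unit vector $\nu$, the function $|\nabla\langle u_i,\nu\rangle|^2$ has Laplacian at least $-o(1)$ and tends to $1$ in $L^1_{\rm loc}$. So $\|du_i\|\le1+o(1)$ on each fixed ball. In particular, $J_i=|u_i^*\mathrm{vol}|\le1+o(1)$.

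We have $c_2=\frac12c_1^2+\frac1{8\pi^2}\operatorname{tr}(F\wedge F)$. On any orthonormal 4-frame, $\operatorname{tr}(F\wedge F)\le|F|^2=\frac14|\mathrm{Rm}|^2$. Hence
$$c_2(\omega_i)\wedge u_i^*\mathrm{vol}\le J_i\,\mu_i+o(1)\,dV_i .$$
The left side and $\mu_i$ have the same limit. So $\int_{B_{10}}|1-J_i|\,d\mu_i\to0$.

Let $\beta_i=(u_i)_*(|1-J_i|\,\mu_i|_{B_{10}})$. By the maximal inequality, there are regular values $t_i\to0$ with
$$\sup_{r>0}\,r^{4-2n}\beta_i(B(t_i,r))\to0. \tag{7}$$
Put $\Sigma_i=\Sigma_{i,t_i}$.

**Claim.** *For any $y_i\in\Sigma_i$ and $r_i\le1$, a subsequence of $(X_i,r_i^{-1}d,y_i)$ converges to a product $\mathbb C^{n-2}\times N$, and $(u_i-t_i)/r_i$ converges to the projection.*

*Proof.* Let $\sigma_i$ be the smallest $r\in(0,1]$ with $\mu_i(B(y_i,r))=\epsilon_0r^{2n-4}$, or $1$ if there is none. There are points $p_i\in B(y_i,\sigma_i)$ with $J_i(p_i)\to1$. This follows from (7) if $\sigma_i<1$, and from smooth convergence off the axis otherwise.

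Fix $R$ and a unit vector $\nu$. For suitable $\delta_i\to0$, the function $f_i=1+\delta_i-|\nabla\langle u_i,\nu\rangle|^2$ is nonnegative on $B(p_i,2R)$. It satisfies $\Delta f_i\le o(1)$ and $f_i(p_i)\to0$. By the weak Harnack inequality, its averages over all balls $B(p_i,r)$ with $r\le R$ tend to $0$ uniformly.

If $\liminf r_i/\sigma_i>0$, the claim now follows from the Cheeger–Colding splitting theorem. In particular, it holds for $r_i=\sigma_i$. By (b), the convergence at that scale is smooth near $y_i$. This gives the claim when $r_i/\sigma_i\to0$ as well. ∎

Consequently, at every scale, the level set $u_i^{-1}(t_i)$ converges smoothly to $\{0\}\times N$ over the regular part of $N$.

### Step 4: the bubble tree

We now argue as in dimension four [AC, Ba]. A *node* with group $G$ is a sequence $(y_i,r_i)$, with $y_i\in\Sigma_i$, whose limit is $\mathbb C^{n-2}\times\mathbb R^4/G$ based at the origin. Its Euler characteristic $\chi$ is that of the part of $\Sigma_i$ enclosed by the approximate unit sphere $S^3/G$.

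We prove by induction on $|G|$ that a node contains finitely many bubbles $N_j$, and that
$$\chi-\frac1{|G|}=\frac1{32\pi^2}\sum_j\int_{N_j}|\mathrm{Rm}|^2 . \tag{8}$$
If $G=1$, the convergence is smooth and both sides vanish.

Otherwise fix $\kappa$ with $1/|G|<\kappa<1/(|G|-1)$, and put
$$s(y)=\sup\{s\le r_i:\vartheta(y,s)\ge\kappa\}.$$
Choose $y_i'\in\Sigma_i\cap B(y_i,r_i)$ such that $s_i=s(y_i')$ is at most twice the infimum of $s$ on this set. Then $s_i/r_i\to0$. By smooth convergence off the axis, $d(y_i,y_i')/r_i\to0$.

Let $\mathbb C^{n-2}\times N$ be the limit at $(y_i',s_i)$. Its asymptotic volume ratio lies in $[1/|G|,\kappa]$ and is the reciprocal of an integer, so it equals $1/|G|$. By the choice of $y_i'$, every point of $N$ has volume density at least $\kappa$. So $N$ is not flat, and its orbifold groups satisfy $|G_p|<|G|$.

If $s_i\ll\rho_i\le r_i$, volume monotonicity shows that $(y_i',\rho_i)$ is again a node. Thus, for large $R$ and $i$, every dyadic annulus of $\Sigma_i$ between the radii $Rs_i$ and $r_i$ is smoothly close to a flat annulus. After rescaling, the radial functions of these annuli are $C^2$-bounded and $C^0$-close to $d(y_i',\cdot)$. So they are $C^1$-close on overlaps, and they patch to a function without critical points. This neck is therefore a cylinder, and has Euler characteristic $0$.

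Each singular point $p\in N$ gives a node at a scale $\epsilon_is_i$, where $\epsilon_i\to0$ slowly. Let $\chi_p$ be its Euler characteristic. Additivity of the Euler characteristic, and the Gauss–Bonnet formula on $N$, give
$$\chi=\chi(N_{\rm reg})+\sum_p\chi_p,\qquad\frac1{32\pi^2}\int_N|\mathrm{Rm}|^2=\chi(N_{\rm reg})+\sum_p\frac1{|G_p|}-\frac1{|G|}.$$

Blow-ups in the necks, or at smaller scales at regular points of $N$, are flat. So the bubbles of our node are $N$ and the bubbles of the nodes at the points $p$. The induction hypothesis for those nodes now gives (8).

Finally, apply (8) to the node at scale $1$, whose group is $\Gamma$. Together with Step 2, this gives the formula for $e_S$. Since $\Gamma\ne1$, there is at least one bubble, so $e_S>0$. ∎
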